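\documentclass[parskip=full]{scrartcl}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amsthm,amssymb,hyperref}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem*{Main}{Main Theorem}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Cl}{\mathrm{Cl}}
\newcommand{\del}{\partial}
\newcommand{\ol}{\overline}
\newcommand{\eps}{\varepsilon}
\newcommand{\wto}{\rightharpoonup}
\newcommand{\dvol}{\,\mathrm{dvol}}
\let\div\relax
\DeclareMathOperator{\div}{div}
\DeclareMathOperator{\scal}{scal}
\DeclareMathOperator{\ric}{ric}
\DeclareMathOperator{\Ein}{Ein}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{Closedness of the Dominant Energy Condition under Low Regularity Limits}
\author{Claude}
\date{Autonomous unpublished manuscript}
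\maketitle

\begin{abstract}
By a theorem of Gromov, lower scalar curvature bounds pass to uniform limits of Riemannian metrics. We prove the corresponding statement for the dominant energy condition on initial data sets $(g,k)$, in all dimensions. It suffices that $g$ converges uniformly and that $k$ converges weakly in $L^2$ with bounded trace. The proof uses spinors whose existence is forced by the spectral flow of Dirac-Witten operators between contracting and expanding data. We deduce that the dominant energy condition for spacetimes is preserved under $C^{0,\alpha}$-convergence to a smooth metric, for every $\alpha>0$, without any gauge condition or bound on derivatives. In particular, every smooth H\"older limit of vacuum spacetimes satisfies it.
\end{abstract}

\section{Introduction}
Curvature depends on two derivatives of the metric, so there is no evident reason for a curvature inequality to survive a limit in which no derivative converges. Gromov \cite{Gromov} discovered that lower bounds on scalar curvature do survive: if smooth metrics with $\scal\geq\kappa$ converge uniformly to a smooth metric, then the limit obeys the same bound. Bamler \cite{Bamler} gave a second proof by Ricci flow, which Burkhardt-Guim \cite{BG} developed into a theory of scalar curvature bounds for continuous metrics.

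In general relativity, the place of such a bound is taken by the \emph{dominant energy condition} (dec). We fix a cosmological constant $\Lambda\in\R$. A Lorentzian metric $\ol g$ satisfies dec if $(\Ein+\Lambda\ol g)(V,W)\geq0$ for all causal vectors $V,W$ in the same half of the light cone. An \emph{initial data set} $(g,k)$, consisting of a Riemannian metric and a symmetric $2$-tensor, satisfies dec if $\rho-\|j\|\geq\Lambda$, where
\begin{equation}\label{eq:constraints}
2\rho=\scal^g+(\tr k)^2-\|k\|^2,\qquad j=\div k-d\tr k.
\end{equation}
By the Gau\ss-Codazzi equations, $\ol g$ satisfies dec precisely when the data induced on all its spacelike hypersurfaces do. We ask whether dec has Gromov's closedness property. As far as we know, this has not been answered even when both $g$ and $k$ converge uniformly. It does not follow from the Riemannian theorem, as $j$ contains derivatives of both tensors.

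For spacetimes, the question belongs to the backreaction problem, which asks what kind of matter can be imitated by small-scale oscillations of the gravitational field. Burnett \cite{Burnett} conjectured that high-frequency limits of vacuum metrics solve the Einstein-massless Vlasov system, whose solutions satisfy dec. Green and Wald \cite{GW} showed, assuming bounded first derivatives, that the effective energy-momentum tensor is traceless and obeys the weak energy condition. These two properties do not imply dec. Huneau and Luk \cite{HL} proved the conjecture in generalized wave coordinates under quantitative derivative bounds, and Luk and Rodnianski \cite{LR} treated angularly regular metrics in a double null gauge. In all these results, the first derivatives of the metrics are bounded at least in $L^2$. The strong energy condition has a derivative-free formulation by optimal transport with good stability properties \cite{CM}, but we know of no such formulation for dec.

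We prove the following.

\begin{Main}[Theorems~\ref{Thm:Data} and~\ref{Thm:Spacetime}]
Let $n\geq2$.
\begin{enumerate}
\item Let $(g_i,k_i)$ and $(g,k)$ be smooth initial data sets on an $n$-manifold. Suppose that $g_i\to g$ locally uniformly, that $k_i\wto k$ weakly in $L^2_{\mathrm{loc}}$, and that $\tr k_i$ is locally uniformly bounded. If all $(g_i,k_i)$ satisfy dec, then so does $(g,k)$.
\item Let $\ol g_i$ and $\ol g$ be smooth Lorentzian metrics on an $(n+1)$-manifold. Suppose that $\ol g_i\to\ol g$ locally uniformly and that the sequence is locally bounded in $C^{0,\alpha}$ for some $\alpha\in(0,1)$. If all $\ol g_i$ satisfy dec, then so does $\ol g$.
\end{enumerate}
\end{Main}

Both statements are local, so neither completeness nor a spin structure is assumed. The first covers uniform convergence of $(g_i,k_i)$ and reduces to Gromov's theorem for $k_i=0$. The second applies in particular to limits of vacuum metrics. We do not know whether its H\"older bound can be dropped, and we make no claim about the Vlasov equation in Burnett's conjecture.

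That weak convergence of $k_i$ suffices is an effect of the momentum density. On Euclidean space, consider $k_i=a(ix^1)(dx^1)^2-b(ix^1)(dx^2)^2$, where $a$ and $b$ are periodic with mean one and disjoint supports. Then $\rho_i=0$, whereas the weak limit has $\rho=-1$. So the inequality $\rho\geq0$ on its own is not preserved.

We now outline the argument. Witten's formula \cite{Witten81,PT} expresses dec, for $\Lambda=0$, as the inequality $\|\ol\nabla\psi\|_{L^2}\leq\|\ol D\psi\|_{L^2}$, where $\ol D$ is the Dirac-Witten operator. This inequality passes to the limit along spinors $\psi_i$ for which $\ol\nabla\psi_i$ converges weakly and $\ol D\psi_i$ converges strongly. As the spin connections are uncontrolled, such spinors cannot be written down. We obtain them from an idea of Gl\"ockle \cite{Gloeckle}: along a path from contracting to expanding data, the spectral flow of a twisted Dirac-Witten operator equals a twisted index. In \cite{Gloeckle}, this \emph{index difference} shows that the space of data strictly satisfying dec on an enlargeable spin manifold is disconnected; see \cite{AG,GicquaudG} for related results on spaces of initial data. We localize it at a point by replacing the almost flat twist bundles with the potential of a harmonic oscillator. Some constant shift of the mean curvature then produces a zero mode, and this zero mode absorbs the oscillations of $g_i$ and of $\tr k_i$ simultaneously. Its tensor square is a differential form, and forms can be controlled without differentiating the metric.

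For spacetimes, the second fundamental forms of a fixed hypersurface need not be bounded. We therefore construct a foliation of prescribed mean curvature for each $\ol g_i$. The energy condition prevents its leaves from jumping. We apply the first statement to the leaves and average over time.

Section~\ref{Sec:Weak} sets up a weak form of dec. Section~\ref{Sec:Index} produces the zero modes and Section~\ref{Sec:Compact} proves their convergence. The foliation is built in Section~\ref{Sec:Foliation}, and Section~\ref{Sec:Main} completes the proof. An estimate for the scalar curvature of H\"older controlled metrics is given in the appendix.

\section{Weak initial data sets and Dirac-Witten operators}\label{Sec:Weak}
Limits of leaves will only have square integrable second fundamental forms. In this section we formulate dec for such data and relate it to spinors. We write $H=\tr k$, and $B_r\subseteq\R^n$ is the ball of radius $r$ around the origin.

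\begin{Def}
Let $g$ be smooth and $k\in L^2_{\mathrm{loc}}$. For $\chi\in C_c^\infty$ and a smooth vector field $X$, put
\[
\mathcal E(g,k;\chi,X)=\int\Big(\tfrac12\big(\scal+H^2-\|k\|^2-2\Lambda\big)\chi^2-\big\langle k-Hg,\nabla(\chi^2X)\big\rangle\Big)\dvol .
\]
We say that $(g,k)$ \emph{satisfies dec weakly} if $\mathcal E\geq0$ whenever $\|X\|<1$.
\end{Def}

For smooth $k$ we have $\mathcal E=\int\chi^2(\rho-\Lambda+j(X))\dvol$, so this is the usual condition. Partitions of unity of the form $\sum\chi_l^2=1$ show that it is local.

We only need spinors on open subsets of $\R^n$. Let $\Cl_n\cong\Lambda^*\R^n$ be the real Clifford algebra, with $e_a^2=-1$ and the standard scalar product. We use the spinor bundle associated to left multiplication of $\mathrm{Spin}(n)$ on $\Cl_n$, and trivialize it by the orthonormal frame $g^{-1/2}\del/\del x^a$. This frame is also denoted by $e_a$. It converges uniformly when the metrics do. Spinors are thus $\Cl_n$-valued functions, and right multiplication by constants commutes with the spin connection $\nabla$ and the Dirac operator $D$.

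Let $e_0\cdot$ act as $+1$ on even and as $-1$ on odd elements. This is a parallel symmetric involution that anticommutes with Clifford multiplication. We set
\[
\ol\nabla_X\psi=\nabla_X\psi-\tfrac12e_0\cdot k(X,-)^\sharp\cdot\psi,\qquad
\ol D\psi=\sum_ae_a\cdot\ol\nabla_{e_a}\psi=D\psi-\tfrac12He_0\cdot\psi .
\]
For smooth data, Witten's formula reads
\begin{equation}\label{eq:Witten}
\ol D^2=\ol\nabla^*\ol\nabla+\tfrac12(\rho-e_0\cdot j^\sharp\cdot).
\end{equation}
Hence smooth data satisfying dec obey
\begin{equation}\label{eq:Ineq}
\|\ol\nabla\psi\|_{L^2}^2+\tfrac\Lambda2\|\psi\|_{L^2}^2\leq\|\ol D\psi\|_{L^2}^2
\end{equation}
for all compactly supported $H^1$-spinors. We need the converse.

\begin{Lem}\label{Lem:Converse}
Let $g$ be smooth and $k\in L^2_{\mathrm{loc}}$. If \eqref{eq:Ineq} holds for all smooth compactly supported $\psi$, then $(g,k)$ satisfies dec weakly.
\end{Lem}
\begin{proof}
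If $\|X\|<1$, there are a smooth function $a$ and a smooth vector field $Y$ with $a^2+\|Y\|^2=1$ and $2aY=X$. The spinor $\psi=\chi(a+Y)$ satisfies $|\psi|^2=\chi^2$ and $\langle e_0\cdot Z\cdot\psi,\psi\rangle=-\chi^2g(Z,X)$. For smooth $k$, formula \eqref{eq:Witten} shows that the right side of \eqref{eq:Ineq} exceeds the left side by $\frac12\mathcal E(g,k;\chi,X)$. This identity is continuous in $k\in L^2_{\mathrm{loc}}$, so it holds in general.
\end{proof}

\section{Zero modes from a local index difference}\label{Sec:Index}
In this section and the next, $(g_i,k_i)$ are smooth initial data sets satisfying dec. We assume that $g_i$ converges locally uniformly to a smooth metric $g$ and that $H_i$ is locally uniformly bounded. Our aim is to find controlled spinors near a given point.

Let $\eps>0$ be small; it will be fixed depending only on $n$. We choose coordinates centered at the point, rescale the data and discard finitely many $i$, so that on $B_{2/\eps}$
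\begin{equation}\label{eq:Norm}
\|g-\delta\|_{C^2}\leq\eps,\qquad|g_i-\delta|\leq\eps,\qquad|H_i|\leq\eps,\qquad|\Lambda|\leq\eps^2 .
\end{equation}
Here $\delta$ is the Euclidean metric. By dec, $\scal^{g_i}\geq-3\eps^2$. Constants $C$ in these two sections depend only on $n$.

For $y\in\R^n$, define $\hat c(y)\psi=(e_0\cdot\psi)y$. This endomorphism is symmetric, squares to $|y|^2$ and anticommutes with $e_0\cdot,\ldots,e_n\cdot$. On elements of degree $p$, the sum $\sum_ae_a\cdot\hat c(e_a)$ acts as $2p-n$. On Euclidean space, $D+\hat c(x)$ is the supersymmetric harmonic oscillator \cite{Witten82}. Its kernel is spanned by the scalar function $v_0=\pi^{-n/4}e^{-|x|^2/2}$.

\begin{Prop}\label{Prop:Modes}
Let $y=x/(1-\eps^2|x|^2)$. For each $i$ and each sign there are a number $m_i^\pm\in[-2\eps,2\eps]$ and a $C^1$-spinor $\phi=\phi_i^\pm$ on $(B_2,g_i)$ with
\begin{equation}\label{eq:Mode}
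D\phi-\tfrac12(\pm H_i+m_i^\pm)e_0\cdot\phi+\hat c(y)\phi=0 .
\end{equation}
If $f$ denotes the component of $\phi$ of degree zero, then
\begin{equation}\label{eq:Bounds}
\sup_{B_1}|\phi|+\|\nabla\phi\|_{L^2(B_1)}\leq C,\qquad
\big\||f|-v_0\big\|_{L^2(B_1)}+\|\phi-f\|_{L^2(B_1)}\leq C\sqrt\eps .
\end{equation}
\end{Prop}
\begin{proof}
We keep $g_i$ and $H_i$ on $B_{1/\eps}$ and cut them off to $\delta$ and $0$ outside $B_{2/\eps}$. This loses the lower scalar curvature bound. As in \cite{CZ}, we compensate by a large potential. Choose $K\geq2$ with $\frac14\scal^{g_i}\geq-K^2$ on $\R^n$. Extend $y$ from $B_2$ to the Lipschitz map $y=b\,x$, where $b=\min\{K,(1-\eps^2|x|^2)^{-1}\}$ on $B_{1/\eps}$ and $b=K$ elsewhere. Then, almost everywhere,
\begin{equation}\label{eq:Potential}
|y|\geq|x|,\qquad|dy-\mathrm{id}|\leq3\eps^2|y|^2,\qquad\tfrac14\scal^{g_i}\geq-\eps^2-\eps^2|y|^2 .
\end{equation}

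The operator $A=D+\hat c(y)$ is self-adjoint on $\{\phi\in H^1:|x|\phi\in L^2\}$ and has compact resolvent. It is odd for the grading $e_0\cdot$. The linear deformation of $(g_i,y)$ to $(\delta,Kx)$ is compactly supported and ends at a harmonic oscillator. So the graded index of $A$ is $1$.

We follow \cite{Gloeckle} and consider the path
\[
A_m=A-\tfrac12(\pm H_i+m)e_0\cdot,\qquad m\in[-2\eps,2\eps].
\]
On $B_{1/\eps}$, this is the Dirac-Witten operator of $(g_i,\pm k_i+\frac mng_i)$ with the potential added. We have $(A-\frac m2e_0\cdot)^2=A^2+\frac{m^2}4$ and $|H_i|\leq\eps$. Hence both end points of the path remain invertible while $H_i$ is scaled down to zero. For $H_i=0$, the path is invertible on $(\ker A)^\perp$ and equals $-\frac m2e_0\cdot$ on $\ker A$. Its spectral flow is therefore $-1$. So some $A_m$ has a kernel element $\phi$ with $\|\phi\|_{L^2}=1$. It is $C^1$ by elliptic regularity.

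We have $\|A\phi\|_{L^2}\leq\frac32\eps$, and the Schr\"odinger-Lichnerowicz formula gives
\[
\|A\phi\|_{L^2}^2=\int\Big(|\nabla\phi|^2+\big(\tfrac14\scal+|y|^2\big)|\phi|^2+\sum_a\big\langle e_a\cdot\hat c(dy(e_a))\phi,\phi\big\rangle\Big)\dvol .
\]
By \eqref{eq:Norm} and \eqref{eq:Potential}, it follows that
\[
\int\Big(|\nabla\phi|^2+(1-C\eps^2)|x|^2|\phi|^2+2|\phi-f|^2\Big)\dvol\leq n+C\eps .
\]
Put $v=|\phi|$, so that $|dv|\leq|\nabla\phi|$. The Euclidean operator $-\Delta+|x|^2$ has ground state $v_0$ with eigenvalue $n$, and its next eigenvalue is $n+2$. Thus $\|v-v_0\|_{L^2}^2+\|\phi-f\|_{L^2}^2\leq C\eps$. This proves the integral bounds in \eqref{eq:Bounds}.

On $B_2$ we have $|D\phi|\leq Cv$ and $\scal\geq-1$. For a Lipschitz function $F$ with compact support in $B_2$, the Schr\"odinger-Lichnerowicz formula for $F\phi$ yields
\[
\|d(Fv)\|_{L^2}\leq\|v\,dF\|_{L^2}+C\|Fv\|_{L^2}.
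\]
Take $F=\chi\max\{v,\tau\}^q$ with $q\geq0$ and let $\tau\to0$. Since $v\,d(\chi v^q)=\frac q{q+1}d(\chi v^{q+1})+\frac1{q+1}v^{q+1}d\chi$, we obtain
\[
\|d(\chi v^{q+1})\|_{L^2}\leq C(q+1)\big\|(|\chi|+|d\chi|)v^{q+1}\big\|_{L^2}.
\]
Moser iteration now gives $\sup_{B_1}v\leq C$.
\end{proof}

\section{A compactness theorem for spinors}\label{Sec:Compact}
The bound on $\nabla\phi_i^\pm$ gives no bound on ordinary derivatives, because the connection coefficients may diverge. We first prove compactness up to a pointwise sign, and then remove the sign ambiguity from the limit. Two-valued limits of spinors are familiar from gauge theory, cf.~\cite{Taubes}.

Let $W=\Cl_n\oplus\Cl_n$ and define $\nu\colon W\to W\otimes_\R W$ by $\nu(\xi)=\xi\otimes\xi/|\xi|$ and $\nu(0)=0$. This map is even, $\mathrm{Spin}(n)$-equivariant and Lipschitz, and
\begin{equation}\label{eq:nu}
\min_\pm|\xi\pm\xi'|\leq|\nu(\xi)-\nu(\xi')| .
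\end{equation}
Away from $0$, it is a double covering of a smooth cone. If $\xi$ is measurable and $w=\nu(\xi)\in H^1_{\mathrm{loc}}$, then the derivatives of $w$ are almost everywhere tangent to this cone on $\{\xi\neq0\}$. There we \emph{define} $d\xi$ by $dw=d\nu_\xi(d\xi)$, and we set $d\xi=0$ on $\{\xi=0\}$. Adding the connection term of $g$ defines $\nabla\xi$. By \eqref{eq:nu}, even Lipschitz functions of $\xi$ are Lipschitz functions of $w$. They therefore lie in $H^1_{\mathrm{loc}}$, and for the piecewise smooth functions used below, the chain rule holds.

\begin{Prop}\label{Prop:Compact}
Let $\xi_i\colon B_1\to W$ be $C^1$, with $\xi_i$ and $\nabla^{g_i}\xi_i$ bounded in $L^2$. After passing to a subsequence, there are measurable maps $\sigma_i\colon B_1\to\{\pm1\}$ and $\xi\colon B_1\to W$ with $\nu(\xi)\in H^1_{\mathrm{loc}}$ such that $\sigma_i\xi_i\to\xi$ in $L^2_{\mathrm{loc}}$ and almost everywhere, and
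\[
\sigma_i\nabla^{g_i}\xi_i\wto\nabla\xi\quad\text{weakly in }L^2(\{\xi\neq0\}).
\]
\end{Prop}
\begin{proof}
The space $W\otimes W\cong\mathrm{End}(W)$ is a left $\Cl_n$-module and a right module over the even part $\Cl_n^0$. The semisimple algebra $\Cl_n\otimes(\Cl_n^0)^{\mathrm{op}}$ acts faithfully on $\Cl_n$, since the monomials in the operators $e_a\cdot$ and $\hat c(e_b)$ form a basis of $\mathrm{End}(\Cl_n)$. Hence $W\otimes W$ embeds as a bimodule into a sum of copies of $\Cl_n$. This embedding turns the diagonal spin action into conjugation. So $w_i=\nu(\xi_i)$ is a tuple of differential forms, and
\[
\sum_a(e_a\otimes1)\cdot\nabla^{g_i}_{e_a}w_i=(d+d^{*_i})w_i ,
\]
where $*_i$ refers to $g_i$.

The forms $w_i$, $dw_i$ and $d{*_i}w_i$ are bounded in $L^2$, and $(*_g-*_i)w_i\to0$ in $L^2$. Thus $(d+d^{*_g})w_i$ is precompact in $H^{-1}_{\mathrm{loc}}$. By ellipticity, a subsequence of $w_i$ converges to some $w$ in $L^2_{\mathrm{loc}}$ and almost everywhere. As $d^{*_i}=\pm{*_i}d{*_i}$, we have
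\begin{equation}\label{eq:Hodge}
(d+d^{*_i})w_i\wto(d+d^{*_g})w\quad\text{in }L^2 .
\end{equation}
In particular, $w\in H^1_{\mathrm{loc}}$. Write $w=\nu(\xi)$ with $\xi$ measurable. By \eqref{eq:nu}, there are signs with $\sigma_i\xi_i\to\xi$. We may assume that $\sigma_i\nabla^{g_i}_{e_a}\xi_i\wto\nabla_{e_a}\xi+E_a$ for some $E_a$.

On $\{\xi\neq0\}$, the linear maps $d\nu_{\sigma_i\xi_i}$ converge boundedly almost everywhere. Therefore
\[
\nabla^{g_i}_{e_a}w_i=d\nu_{\sigma_i\xi_i}(\sigma_i\nabla^{g_i}_{e_a}\xi_i)\wto\nabla_{e_a}w+d\nu_\xi(E_a)
\]
on this set. Write $E_a=\mu_a\xi+E_a^\perp$ with $E_a^\perp\perp\xi$. Comparison with \eqref{eq:Hodge} gives
\[
0=|\xi|\sum_a(e_a\otimes1)\cdot d\nu_\xi(E_a)=\sum_a(e_a\cdot E_a)\otimes\xi+\sum_a(e_a\cdot\xi)\otimes E_a^\perp .
\]
The two sums are orthogonal, and the vectors $e_a\cdot\xi$ are linearly independent. The vanishing of the second sum gives $E_a^\perp=0$. The vanishing of the first then gives $\mu_a=0$.
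\end{proof}

We apply this to the pairs $\xi_i=(\phi_i^+,\phi_i^-)$. For $q\in\Cl_n$, let $q_0$ and $q_1$ denote its even and odd parts.

\begin{Prop}\label{Prop:Frame}
Suppose that $\eps$ is small enough, depending only on $n$. After passing to a subsequence and possibly replacing $\phi_i^-$ by $-\phi_i^-$, there are measurable signs $\sigma_i$ and spinors $\phi^\pm\in H^1\cap C^0$ on $B_{1/4}$ such that
\begin{enumerate}
\item $\sigma_i\phi_i^\pm\to\phi^\pm$ boundedly almost everywhere, and $\sigma_i\nabla^{g_i}\phi_i^\pm\wto\nabla\phi^\pm$ in $L^2$;
\item the endomorphism $\Psi\colon q\mapsto\phi^+q_0+\phi^-q_1$ of $\Cl_n$ is invertible at each point.
\end{enumerate}
\end{Prop}
\begin{proof}
Let $\xi=(\phi^+,\phi^-)$ be the limit from Proposition~\ref{Prop:Compact}, and let $\phi$ be one of its two entries. Denote by $f$ the component of $\phi$ of degree zero, and by $\phi_{ab}=-\phi_{ba}$ those of degree two. We first bound $|f|$ from below. In this proof, $\del_a$ is differentiation along the frame field $e_a$ of $g$.

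By \eqref{eq:Mode} and \eqref{eq:Bounds}, we have $|\xi|\leq C$ and $|\sum_ae_a\cdot\del_a\phi|\leq C$ almost everywhere on $B_1$. The part of degree one of the latter inequality reads
\begin{equation}\label{eq:DegOne}
\Big|\del_af+\sum_b\del_b\phi_{ab}\Big|\leq C .
\end{equation}
For $t>0$, let $\zeta=\max\{-t,\min\{t,f\}\}$. With $\hat\xi=\xi/|\xi|$, the maps $Z=\zeta\hat\xi$ and $Y=\phi_{ab}\hat\xi$, extended by zero, are even Lipschitz functions of $\xi$. So they lie in $H^1_{\mathrm{loc}}$. Since $d\hat\xi\perp\hat\xi$,
\[
\langle\del_aZ,\del_bY\rangle-\langle\del_bZ,\del_aY\rangle=\del_a\zeta\,\del_b\phi_{ab}-\del_b\zeta\,\del_a\phi_{ab},\qquad\langle Y,dZ\rangle=\phi_{ab}\,d\zeta .
\]
We integrate the first expression against $\chi^2$, for a cut-off function $\chi\geq0$, and move the derivatives off $Y$. The second derivatives of $Z$ cancel. Summing over $a<b$, we get
\[
\Big|\int\chi^2\sum_{a,b}\del_a\zeta\,\del_b\phi_{ab}\Big|\leq C\int(\chi|d\chi|+\chi^2)|d\zeta| .
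\]
Testing \eqref{eq:DegOne} with $\chi^2\del_a\zeta$ therefore yields
\[
\int\chi^2\big|d(t-|f|)_+\big|^2=\int\chi^2|d\zeta|^2\leq C\int_{\{|f|<t\}}(\chi^2+|d\chi|^2).
\]

Let $a(t,r)$ be the measure of $\{|f|<t\}\cap B_r$, and let $t_0=\frac12\inf_{B_1}v_0$. We apply the embedding $W^{1,1}\subseteq L^{n/(n-1)}$ to $\chi(t-|f|)_+$ and use the Cauchy-Schwarz inequality. This gives
\[
(t-t')\,a(t',r')^{\frac{n-1}n}\leq\frac C{r-r'}\,a(t,r)\qquad\text{for }0<t'<t\leq t_0,\quad\tfrac12\leq r'<r\leq1 .
\]
By \eqref{eq:Bounds}, $a(t_0,1)\leq C\eps$. For small $\eps$, De Giorgi's iteration thus shows $a(t_0/2,1/2)=0$. In other words, $|f^\pm|\geq t_0/2$ almost everywhere on $B_{1/2}$.

Multiply $\xi$ and all $\sigma_i$ by the sign of $f^+$. On the set where $f^+\geq t_0/2$ and $|\xi|\leq C$, the map $\nu$ has a smooth inverse. So now $\xi\in H^1_{\mathrm{loc}}(B_{1/2})$, and $\nabla\xi$ is its ordinary weak covariant derivative. Since $\xi$ vanishes nowhere, the first claim follows.

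The $H^1_{\mathrm{loc}}$-function $f^-$ omits the interval $(-t_0/2,t_0/2)$. It therefore has a constant sign, which we may take to be positive. Then $\|\phi^\pm-v_0\|_{L^2(B_{1/2})}\leq C\sqrt\eps$ by \eqref{eq:Bounds}. Moreover, \eqref{eq:Norm} and \eqref{eq:Mode} imply $|(D+\hat c(y))(\phi^\pm-v_0)|\leq C\eps$. By interior $L^p$-estimates, $\phi^\pm$ is continuous and $|\phi^\pm-v_0|\leq C\sqrt\eps$ on $B_{1/4}$. So $\Psi$ is uniformly close to $v_0\,\mathrm{id}$.
\end{proof}

\section{A foliation of prescribed mean curvature}\label{Sec:Foliation}
We turn to spacetimes and assume the hypotheses of the second part of the Main Theorem. The purpose of this section is to find slices to which the preceding results apply. Hypersurfaces of prescribed mean curvature were constructed by Gerhardt \cite{Gerhardt} and Bartnik \cite{Bartnik}. Their estimates involve derivatives of the ambient metric, so we rely on minimality and on dec instead.

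Fix a point and a unit timelike vector there. We choose Gaussian coordinates in which the point is the origin, the vector is $\del_t$, and $\ol g=-dt^2+g_t$. Put $k_t=\frac12\del_tg_t$ and $H_t=\tr k_t$. After rescaling, the chart contains $\{|x|,|t|\leq4\}$, and for large $i$ all metrics are uniformly within $\eps_0$ of the Minkowski metric. Here $\eps_0>0$ is a small dimensional constant.

We leave the metrics unchanged on $Q=\{|x|,|t|<3\}$, cut them off to the Minkowski metric and extend them periodically in all variables. They are then defined on $T^n\times\R$, with $\ol g$ still in Gaussian form, and dec holds on $Q$. Constants $C$ may now depend on $\ol g$, $\Lambda$ and the H\"older bound, but not on $i$. We always take $i$ to be large.

\begin{Thm}\label{Thm:Foliation}
There are $\beta\in(0,\alpha)$ and smooth functions $u_i(x,s)$ whose graphs $t=u_i(x,s)$ over $B=B_{1/2}$, for $s\in[-1,1]$, lie in $Q$ and are $\ol g_i$-spacelike. The induced data $(g_{i,s},k_{i,s})$ have the following properties.
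\begin{enumerate}
\item Uniformly in $s$, we have $g_{i,s}\to g_s$ in $C^{0,\beta}(\ol B)$ and $\tr k_{i,s}\to H_s$ in $C^0(\ol B)$.
\item The norms $\|k_{i,s}\|_{L^2(B)}$ are bounded independently of $i$ and $s$.
\item As functions of $(x,s)$, the tensors $k_{i,s}$ converge to $k_s$ weakly in $L^2(B\times(-1,1))$.
\end{enumerate}
\end{Thm}

By a \emph{scale function} we mean a smooth periodic function $\ell(x,s)\in(0,1]$ with $|d\ell|\leq\eps_0$. We prescribe the mean curvature
\[
h_s(x,t)=H_t(x)+\ell(x,s)^{-2}(t-s).
\]
Let $\mu_i$ be the volume density of $\ol g_i$. Let $\mathcal V_i(x,t,p)$ be the volume density of a graph passing through $(x,t)$ with slope $p$. Choose a cut-off function $\omega$ that equals $1$ on $B_1$ and is supported in $B_2$, and set
\[
F_i(x,t,p)=\tfrac12|p|^2+\omega(p/p_0)\big(1-\mathcal V_i(x,t,p)-\tfrac12|p|^2\big).
\]
If first $p_0>0$ and then $\eps_0$ are chosen small, we have $\frac12\leq\del_p^2F_i\leq2$. We consider minimizers in $H^1(T^n)$ of
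\[
J_s(u)=\int_{T^n}\Big(F_i(x,u,du)+\int_s^{u(x)}h_s\,\mu_i\,dt\Big)dx .
\]
They exist by the direct method.

We use the following regularity theorem of Giaquinta and Giusti \cite{GG82,GG83}, see also \cite[Ch.~7 and~8]{Giusti}. Let $\mathcal F(z,v,p)$ be $C^2$ in $p$, with
\[
C^{-1}\leq\del_p^2\mathcal F\leq C,\qquad|\mathcal F(z,v,0)|+|\del_p\mathcal F(z,v,0)|^2\leq C(1+v^2).
\]
Suppose that $(1+|p|^2)^{-1}\mathcal F$ is $\alpha$-H\"older in $(z,v)$ on bounded sets, uniformly in $p$. Then scalar local minimizers of $\int_{B_2}\mathcal F(z,v,dv)\,dz$ are bounded in $C^{1,\beta'}(B_1)$. The exponent $\beta'>0$ and the bound depend only on these data and on a bound for $\|v\|_{H^1(B_2)}$.

\begin{Lem}\label{Lem:Regular}
There are $\beta\in(0,\alpha)$ and positive numbers $\eta_i\to0$ with the following property. For every scale function, every $s$, every minimizer $u$ of $J_s$ and every $x_0$, the function
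\[
v(z)=\ell_0^{-1}\big(u(x_0+\ell_0z)-s\big),\qquad\ell_0=\ell(x_0,s),
\]
satisfies $\|v\|_{C^{1,\beta}(B_1)}\leq\eta_i$. The graph of $u$ is smooth and spacelike, with mean curvature $h_s$.
\end{Lem}
\begin{proof}
Put $e=|du|^2+\ell^{-2}(u-s)^2$ and $\eps_i=\|\ol g_i-\ol g\|_{C^0}$. For the limit metric, $F(x,t,0)=1-\mu(x,t)$, $\del_pF(x,t,0)=0$ and $H_t\mu=\del_t\mu$. After subtracting $1-\mu(x,s)$, the integrand of $J_s$ therefore lies between $c^{-1}e-C\eps_i$ and $ce+C\eps_i$, where $c$ depends only on $n$.

Let $U_l$ be the ball of radius $l$ around $x_0$ for the metric $\ell(\cdot,s)^{-2}\delta$. Take $\chi$ with $\chi=1$ on $U_l$, $\chi=0$ outside $U_{l+1}$ and $|d\chi|\leq\ell^{-1}$. Comparing $u$ with $s+(1-\chi)(u-s)$ gives
\[
\int_{U_l}e\leq c'\int_{U_{l+1}\setminus U_l}e+C\eps_i|U_{l+1}|,
\qquad\text{so}\qquad
\int_{U_l}e\leq\frac{c'}{c'+1}\int_{U_{l+1}}e+C\eps_i|U_{l+1}| .
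\]
Here $c'$ depends only on $n$, and $|U_l|\leq Cl^n\exp(n\eps_0l)\,\ell_0^n$. For small $\eps_0$, iteration yields $\int_{U_3}e\leq C\eps_i\ell_0^n$. Hence $\|v\|_{H^1(B_2)}^2\leq C\eps_i$.

The rescaled integrands satisfy the hypotheses of the regularity theorem with uniform constants. Interpolation gives the claimed estimate for any $\beta<\min\{\alpha,\beta'\}$. In particular, $|du|<p_0$, and there $F_i=1-\mathcal V_i$. So the Euler-Lagrange equation says that the graph has mean curvature $h_s$. Smoothness follows from Schauder theory.
\end{proof}

We now specify the scale functions. Let $\kappa(x,s)\in[0,1]$ be a periodically extended cut-off function that equals $1$ on $\{|x|,|s|\leq1\}$ and is supported in $\{|x|,|s|\leq2\}$. Put
\[
\ell_\theta=\ell_*+\theta\,(\sqrt{\eta_i}-\ell_*)\,\kappa,\qquad\theta\in[0,1].
\]
The constant $\ell_*\in(0,\sqrt{\eta_i})$ depends on $i$. We take it so small that $\ell_*^2\sup|\ric^{\ol g_i}|\leq\eta_i$, and that for $\theta=0$ the integrand of $J_s$ is strictly convex in $(t,p)$ on $\{|t-s|\leq\ell_*,\ |p|\leq1\}$. The latter is possible because its second $t$-derivative grows like $\ell_*^{-2}$, while its other second derivatives do not depend on $\ell_*$.

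Below, $o(1)$ refers to $i\to\infty$ and is uniform in $\theta$, $s$ and the minimizer. Let $e_0$ be the future unit normal of a minimizing graph. Lemma~\ref{Lem:Regular} gives
\begin{equation}\label{eq:h}
\ell+|d\ell|=o(1),\qquad dh_s(e_0)=(1+o(1))\ell^{-2},\qquad-\del_sh_s=(1+o(1))\ell^{-2}.
\end{equation}
The last relation holds wherever $|t-s|\leq\ell$. In terms of the normal component of a variation, the linearization of $h_s-H$ at a solution is
\[
L=-\Delta+V+dh_s(e_0),\qquad V=\|k\|^2+\ric^{\ol g_i}(e_0,e_0).
\]

\begin{Lem}\label{Lem:Stable}
On every minimizing graph, the negative part $V_-$ of $V$ satisfies
\begin{equation}\label{eq:Form}
\int V_-f^2\leq o(1)\int\big(|df|^2+\ell^{-2}f^2\big)\qquad\text{for all }f\in H^1(T^n).
\end{equation}
In particular, $L$ is positive definite.
\end{Lem}
\begin{proof}
Where $\kappa=0$, we have $V_-\leq C\eta_i\ell^{-2}$ by the choice of $\ell_*$. Suppose that $\kappa(x_0,s)>0$. Then the graph over the ball of radius $\ell_0$ around $x_0$ lies in $Q$. Applying dec to the null vectors $e_0\pm e_a$ gives $\Ein(e_a,e_a)\geq-\rho$, and therefore $\ric(e_0,e_0)\geq-\frac2{n-1}\rho$. Together with $\rho\geq\Lambda$ and \eqref{eq:constraints}, this implies
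\begin{equation}\label{eq:Vscal}
\max\{V_-,\|k\|^2\}\leq\scal+H^2+2|\Lambda| .
\end{equation}

Rescale this ball to unit size. By Lemma~\ref{Lem:Regular} and the H\"older bound on $\ol g_i$, the induced metric is within $C(\eta_i+\ell_0^\alpha)=o(1)$ of a constant metric in $C^{0,\beta}$. The rescaled values of $H$ and $\Lambda$ are $o(1)$, so the rescaled scalar curvature is at least $-o(1)$. Proposition~\ref{Prop:Scal} and \eqref{eq:Vscal} now bound $\int V_-f^2$ over the ball of radius $\ell_0/4$ by $o(1)\int(|df|^2+\ell^{-2}f^2)$ over the ball of radius $\ell_0$. As $\ell$ varies slowly, we can cover $\{\kappa(\cdot,s)>0\}$ by such smaller balls so that the larger ones have bounded overlap. Summing proves \eqref{eq:Form}. Positivity of $L$ then follows from \eqref{eq:h}.
\end{proof}

\begin{Lem}\label{Lem:Unique}
For all $\theta$ and $s$, the minimizer $u_s$ of $J_s$ is unique. It depends smoothly on $s$.
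\end{Lem}
\begin{proof}
Fix $i$. By Lemma~\ref{Lem:Regular} and Schauder estimates, the set of triples $(\theta,s,u)$ with $u$ minimizing is compact in the smooth topology, modulo the period. By Lemma~\ref{Lem:Stable}, the implicit function theorem applies at each of these triples. Let $\Theta$ be the set of those $\theta$ for which uniqueness holds for all $s$. By convexity, $0\in\Theta$.

The set $\Theta$ is open. Otherwise there would be pairs of distinct minimizers with parameters $(\theta_l,s_l)\to(\theta,s)$ and $\theta\in\Theta$. Both members would converge to the unique minimizer for $(\theta,s)$, contradicting the local uniqueness in the implicit function theorem. For $\theta\in\Theta$, the same reasoning shows that $u_s$ is smooth in $s$. By compactness, $\del_su_s$ is bounded independently of $\theta\in\Theta$.

Now let $\theta$ lie in the closure of $\Theta$. The Arzel\`a-Ascoli theorem provides a continuous family $(u_s)_{s\in\R}$ of minimizers for $\theta$. Let $u'$ be any minimizer of $J_s$, and suppose that $u'>u_s$ somewhere. As $u_{s'}\to\infty$ for $s'\to\infty$, there is an $s'>s$ such that $u_{s'}$ touches $u'$ from above, say at $(x,t)$. Comparing the mean curvatures there gives $h_s(x,t)\leq h_{s'}(x,t)$.

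On the other hand, $|t-s|\leq\eta_i\ell(x,s)$ and $|t-s'|\leq\eta_i\ell(x,s')$. Hence $|t-\tau|\leq\ell(x,\tau)$ for all $\tau\in[s,s']$. By \eqref{eq:h}, the function $\tau\mapsto h_\tau(x,t)$ is strictly decreasing on this interval, which is a contradiction. The case in which $u'<u_s$ somewhere is symmetric. So $\Theta$ is closed, and $\Theta=[0,1]$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:Foliation}]
We take $\theta=1$ and $u_i(\cdot,s)=u_s$. On $\{|x|,|s|\leq1\}$ we have $\ell=\sqrt{\eta_i}$. By Lemma~\ref{Lem:Regular}, $u_s-s\to0$ in $C^{1,\beta}$ there, and $\ell^{-2}|u_s-s|\leq\sqrt{\eta_i}$. This gives the first claim. The second follows from \eqref{eq:Vscal} and Proposition~\ref{Prop:Scal}, applied with $f=1$ on balls of a fixed small radius.

For the third claim, decompose $(\del_su_i)\del_t=N_ie_0+Y_i$ into normal and tangential parts. Then
\begin{equation}\label{eq:ADM}
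\del_sg_{i,s}=2N_ik_{i,s}+\mathcal L_{Y_i}g_{i,s},\qquad N_i=(1+o(1))\del_su_i,\qquad|Y_i|\leq o(1)|\del_su_i| .
\end{equation}
We first show that $N_i\to1$ in $L^2(T^n\times(-1,1))$. Differentiating $H=h_s$ gives $LN_i=-\del_sh_s>0$. Since $L$ is positive definite, $N_i\geq0$. Put $P=(N_i-1)_+$ and test the equation with $\ell^2P$. By \eqref{eq:h},
\[
\int\Big(|d(\ell P)|^2+(1-o(1))P^2\Big)\leq o(1)\int P+\int V_-\big(2(\ell P)^2+\ell^2\big).
\]
By \eqref{eq:Form}, it follows that $P\to0$ in $L^2(T^n)$, uniformly in $s$. Also, $\int_{-1}^1\del_su_i\,ds\to2$ uniformly in $x$. So the integral of $N_i-1$ tends to zero. Thus $(1-N_i)_+$, which is bounded by $1$, tends to zero in $L^2$ as well. We also obtain
\begin{equation}\label{eq:Shift}
\sup_x\int_{-1}^1|Y_i|\,ds\longrightarrow0 .
\end{equation}

We cannot pass to the limit in \eqref{eq:ADM} directly, since the Lie derivative involves derivatives of $g_{i,s}$. Instead, we test with tensors of bounded divergence. Let $w,z\in C_c^\infty(B\times(-1,1))$. Write $a_i^{bc}=\sqrt{\det g_{i,s}}\,g_{i,s}^{bc}$, and define $a^{bc}$ likewise using $g_s$. For each $s$, let $w_i$ and $z_i$ vanish on $\del B$ and solve
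\[
\del_b(a_i^{bc}\del_cw_i)=R:=\del_b(a^{bc}\del_cw),\qquad\del_b(a_i^{bc}\del_cz_i)=S:=\del_b(a^{bc}\del_cz).
\]
By the first claim and the Schauder estimates for equations in divergence form, $w_i\to w$ and $z_i\to z$ in $C^1(\ol B)$, uniformly in $s$. So the symmetric tensors
\[
T_i=dw_i\odot dz_i-\tfrac12\langle dw_i,dz_i\rangle g_{i,s}
\]
converge uniformly to the corresponding tensor $T$ of $w$, $z$ and $g_s$. Their divergences $\frac12(\Delta w_i\,dz_i+\Delta z_i\,dw_i)$ are uniformly bounded.

The integral $\int_B(a_i(dw_i,dz_i)+Rz_i+Sw_i)\,dx$ is stationary with respect to $w_i$ and $z_i$, and it vanishes for $s$ near $\pm1$. Integrating its $s$-derivative gives
\[
\iint\langle\del_sg_{i,s},T_i\rangle\dvol\,ds=\iint(z_i\,\del_sR+w_i\,\del_sS)\,dx\,ds .
\]
The same identity holds for $g_s$, so the right side converges to $2\iint\langle k_s,T\rangle\dvol\,ds$. On the left side, we insert \eqref{eq:ADM}. After an integration by parts on $B$, both the interior and the boundary contribution of $\mathcal L_{Y_i}g_{i,s}$ tend to zero by \eqref{eq:Shift}. Moreover, $N_iT_i\to T$ in $L^2$.

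Hence every weak accumulation point $k'$ of $(k_{i,s})$ satisfies $\iint\langle k'-k,T\rangle=0$. By the first claim, $k'-k$ is trace-free, so it is orthogonal to all tensors $dw\odot dz$. These span all smooth compactly supported symmetric tensors, because
\[
2f\,dx^b\odot dx^c=d(fx^b)\odot dx^c+d(fx^c)\odot dx^b-df\odot d(x^bx^c)
\]
and the polynomials may be cut off outside the support of $f$. Thus $k'=k$.
\end{proof}

\section{Closedness of the dominant energy condition}\label{Sec:Main}
We can now prove both parts of the Main Theorem. For initial data sets, we allow the limit $k$ to be merely square integrable.

\begin{Thm}\label{Thm:Data}
Let $(g_i,k_i)$ be smooth initial data sets satisfying dec. Suppose that $g_i$ converges locally uniformly to a smooth metric $g$, that $k_i\wto k$ in $L^2_{\mathrm{loc}}$, and that $\tr k_i$ is locally uniformly bounded. Then $(g,k)$ satisfies dec weakly.
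\end{Thm}
\begin{proof}
The statement is local. We may thus assume \eqref{eq:Norm} and work on $B_{1/4}$ with the subsequence from Proposition~\ref{Prop:Frame}. We may also assume that the numbers $m_i^\pm$ converge. For $q\in C_c^\infty(B_{1/4},\Cl_n)$, put
\[
\psi_i=\phi_i^+q_0+\phi_i^-q_1,\qquad\psi=\Psi q .
\]
Then $\sigma_i\psi_i\to\psi$ boundedly almost everywhere, and $\sigma_i\nabla^{g_i}\psi_i\wto\nabla\psi$. Since $k_i\wto k$, it follows that $\sigma_i\ol\nabla\psi_i\wto\ol\nabla\psi$ and $\sigma_i\ol D\psi_i\wto\ol D\psi$ in $L^2$. Here the operators applied to $\psi_i$ are those of $(g_i,k_i)$.

Right multiplication by $q_0$ commutes with $e_0\cdot$, and right multiplication by $q_1$ anticommutes with it. Therefore
\begin{align*}
\ol D\psi_i={}&\big(D\phi_i^+-\tfrac12H_ie_0\cdot\phi_i^+\big)q_0+\big(D\phi_i^-+\tfrac12H_ie_0\cdot\phi_i^-\big)q_1\\
&+\sum_ae_a\cdot\big(\phi_i^+\,dq_0(e_a)+\phi_i^-\,dq_1(e_a)\big).
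\end{align*}
By \eqref{eq:Mode}, the first two brackets equal $\frac12m_i^\pm e_0\cdot\phi_i^\pm-\hat c(y)\phi_i^\pm$. This expression contains neither $H_i$ nor any derivative. So $\sigma_i\ol D\psi_i$ converges \emph{strongly} in $L^2$. Inequality \eqref{eq:Ineq} holds for each $\psi_i$, and by lower semicontinuity it holds for $\psi$.

Finally, let $\psi$ be any smooth spinor with compact support in $B_{1/4}$. Then $\Psi^{-1}\psi\in H^1\cap C^0$, and its mollifications $q^{(l)}$ satisfy $\Psi q^{(l)}\to\psi$ both in $H^1$ and uniformly. Hence $\psi$ satisfies \eqref{eq:Ineq}, and Lemma~\ref{Lem:Converse} applies.
\end{proof}

\begin{Thm}\label{Thm:Spacetime}
Let $\ol g_i$ be smooth Lorentzian metrics satisfying dec. Suppose that they are locally bounded in $C^{0,\alpha}$ for some $\alpha\in(0,1)$ and converge locally uniformly to a smooth Lorentzian metric $\ol g$. Then $\ol g$ satisfies dec.
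\end{Thm}
\begin{proof}
We use the setting of Theorem~\ref{Thm:Foliation}. Fix $\chi\in C_c^\infty(B)$ and a smooth vector field $X$ on $\ol B$ with $\|X\|_{g_0}<1$. Let $I$ be a closed interval around $0$, so short that $\|X\|_{g_s}<1$ for all $s\in I$. Consider the affine functionals
\[
\mathcal A_s(k')=\mathcal E(g_s,k_s;\chi,X)-\int_B\big\langle k'-k_s,\ \chi^2k_s+\nabla(\chi^2X)\big\rangle\dvol ,
\]
where all operations refer to $g_s$. If $\tr k'=H_s$, then
\begin{equation}\label{eq:Concave}
\mathcal A_s(k')=\mathcal E(g_s,k';\chi,X)+\tfrac12\int_B\chi^2\|k'-k_s\|^2\dvol .
\end{equation}

Take any sequence $s_i\in I$. By the first two claims of Theorem~\ref{Thm:Foliation}, each subsequence has a further subsequence along which $s_i\to s$, $g_{i,s_i}\to g_s$ uniformly and $k_{i,s_i}\wto k'$ in $L^2(B)$, with $\tr k'=H_s$. Theorem~\ref{Thm:Data} and \eqref{eq:Concave} give $\mathcal A_s(k')\geq0$. Consequently,
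\[
\liminf_{i\to\infty}\ \inf_{s\in I}\mathcal A_s(k_{i,s})\geq0 .
\]
The limit $k'$ may well differ from $k_s$. However, by the third claim of Theorem~\ref{Thm:Foliation}, the difference disappears on average:
\[
\int_I\mathcal E(g_s,k_s;\chi,X)\,ds=\lim_{i\to\infty}\int_I\mathcal A_s(k_{i,s})\,ds\geq0 .
\]
Shrinking $I$, we obtain $\mathcal E(g_0,k_0;\chi,X)\geq0$. So $\rho-\|j\|\geq\Lambda$ holds at the chosen point for the chosen unit timelike vector. Both were arbitrary, and hence $\ol g$ satisfies dec.
\end{proof}

\appendix
\section{An upper bound for the scalar curvature of H\"older controlled metrics}
\begin{Prop}\label{Prop:Scal}
For $\beta\in(0,1)$ there are $\eta_0,C>0$, depending only on $n$ and $\beta$, with the following property. Let $g$ be a smooth metric on $B_1$ and let $\eta\leq\eta_0$. Suppose that $\scal\geq-\eta$ and that $\|g-g_*\|_{C^{0,\beta}}\leq\eta$ for a constant metric $\frac12\delta\leq g_*\leq2\delta$. Then
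\[
\int_{B_{1/4}}|\scal|\,f^2\leq C\eta\,\|f\|_{H^1(B_1)}^2\qquad\text{for all }f\in H^1(B_1).
\]
\end{Prop}
\begin{proof}
Solve $\Delta_gy^a=0$ on $B_{3/4}$ with $y^a=x^a$ on the boundary. Schauder estimates give $\|y-x\|_{C^{1,\beta}}\leq C\eta$, so $y$ is a harmonic chart. Fix a point of $\ol B_{1/4}$ and change $y$ affinely, so that the point is the origin and $g=\delta+h$ with $h(0)=0$. For $r$ below a dimensional constant, we have $|h|\leq C\eta r^\beta$ on $\{|y|\leq2r\}$.

Let $\lambda=\log\sqrt{\det g}$. In harmonic coordinates,
\[
\scal=-\Delta_g\lambda+g^{ab}\Gamma^c_{ad}\Gamma^d_{bc},\qquad\del_bh_{ab}=\del_a\lambda+O(|h||\del h|).
\]
The quadratic term equals $-\frac14|\del h|^2+\frac12\del_ch_{ab}\,\del_bh_{ac}+O(|h||\del h|^2)$. Furthermore,
\[
\del_ch_{ab}\,\del_bh_{ac}=\del_bh_{ab}\,\del_ch_{ac}+\del_c\big(h_{ab}\,\del_bh_{ac}-h_{ac}\,\del_bh_{ab}\big).
\]
Let $\chi$ be a standard cut-off function that equals $1$ on $\{|y|\leq r\}$ and is supported in $\{|y|<2r\}$. We use $dy=e^{-\lambda}\dvol$ and $-e^{-\lambda}\Delta_g\lambda=\Delta_ge^{-\lambda}-e^{-\lambda}|d\lambda|^2$. Integration by parts gives
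\begin{align*}
\int\chi^2\scal\,dy\leq{}&\int(e^{-\lambda}-1)\Delta_g(\chi^2)\dvol-\int\chi^2\Big(\tfrac12|d\lambda|^2+\tfrac14|\del h|^2\Big)dy\\
&+C\int|h|\big(\chi|d\chi||\del h|+\chi^2|\del h|^2\big)dy .
\end{align*}
As the chart is harmonic, $|\Delta_g(\chi^2)|=|g^{ab}\del_a\del_b(\chi^2)|\leq Cr^{-2}$. For small $\eta$, Young's inequality lets us absorb the terms containing $\del h$. So the right side is at most $C\eta r^{n-2+\beta}$.

Since $|\scal|\leq\scal+2\eta$, the restriction of $|\scal|\,dx$ to $B_{1/4}$ gives mass at most $C\eta r^{n-2+\beta}$ to every ball of radius $r$. The trace inequality \cite[Sec.~1.4]{Mazya} states that a measure $\mathfrak m$ supported in $B_1$ with $\mathfrak m(B_r(z))\leq Mr^{n-2+\beta}$ for all balls satisfies $\int f^2\,d\mathfrak m\leq CM\|f\|_{H^1(\R^n)}^2$. Applying it to a cut-off of $f$ proves the claim.
\end{proof}

\end{document}
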